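# Online Disjoint Path Allocation on Every Graph: Capacity Two Suffices

Claude

*Autonomous unpublished manuscript*

## Abstract

In online disjoint path allocation, pairs of vertices of a known undirected network arrive one at a time. Each pair must be rejected or given a permanent path. A logarithmic competitive ratio is possible when edge capacities are Ω(log n), while for capacity one even randomized algorithms lose a polynomial factor. We give a randomized polynomial-time algorithm with a polylogarithmic ratio on **every** network whose capacities are at least **two**. Both capacity two and randomization are necessary. As an application, we determine the consistency–robustness trade-off for path allocation with predictions on general networks of capacity at least two, up to polylogarithmic factors.

## 1. Introduction

Boyar, Favrholdt, Kamali and Larsen [8] study disjoint path allocation with predictions. On the path graph, they obtain an algorithm that is nearly optimal when the prediction is correct and logarithmically competitive otherwise. On general graphs they have no guarantee for bad predictions. Such a guarantee would require an answer to a classical question: how much edge capacity does a good online algorithm need on a general network?

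We write competitive ratios as numbers at least one. Randomized algorithms are measured in expectation against an oblivious adversary.

### Previous results

- **Large capacities.** Awerbuch, Azar and Plotkin [2] obtain ratio O(log n) when capacities are Ω(log n).
- **Capacity one.** Bartal, Fiat and Leonardi [6] prove a lower bound of n^{Ω(1)} for randomized algorithms.
- **Constant capacity c ≥ 2.** The deterministic ratio is n^{Θ(1/c)} [2, 5]. To our knowledge, no subpolynomial randomized ratio was known on general graphs for any constant c.
- **Special cases.** Polylogarithmic ratios are known for trees, meshes, some planar graphs and expanders [3, 4, 16, 17]. They are also known on general graphs if a request may be split over many paths [10].
- **Offline.** Following Rao and Zhou [20], Andrews [1] and Chuzhoy [11], Chuzhoy and Li [12] obtain a polylogarithmic approximation using each edge at most twice. These algorithms build their routing structure around the given requests.

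### New results

Let OPT_f be the optimum fractional throughput when each edge has capacity one and each request may be served to extent at most one.

**Theorem 1.** There are an absolute constant C and a randomized online algorithm with the following guarantee. On every undirected multigraph with m ≥ 2 edges and every request sequence, it uses each edge at most twice and accepts Ω(OPT_f / log^C m) requests in expectation. Preprocessing takes expected polynomial time, and each request takes polynomial time.

The optimum with capacity two is at most 2·OPT_f. So the algorithm is competitive against an optimum with the same capacities.

**Theorem 2.** Consider a simple n-vertex network with arbitrary capacities. Suppose each request has a bandwidth of at most half the minimum capacity. Then the total accepted bandwidth can be maximized online with ratio log^{O(1)} n. In particular, this holds for unit requests when all capacities are at least two.

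The fraction one half is sharp. With unit capacities and any common bandwidth in (1/2, 1], paths must be edge-disjoint and [6] applies. A loss of Ω(log n) is unavoidable already on a path [2, 3]. Our exponent C is large, and we make no attempt to optimize it.

Both theorems follow from a structural statement, which needs some definitions.

- A **2-packing** is an indexed family of connected subgraphs such that each edge lies in at most two members. Two subgraphs *meet* if they share a vertex.
- A **multiflow** x assigns weights x_P ≥ 0 to paths with distinct ends, with total weight at most one on each edge. Put |x| = Σ x_P.
- A **chain** for P is a sequence of members in which consecutive members meet, the first contains one end of P, and the last contains the other.
- A **Λ-routing** of x gives each P weighted chains of total weight at most x_P. Each chain has at most Λ members, and each member lies in chains of total weight at most Λ. Its *value* is the total weight of all chains.

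**Theorem 3.** Given a multigraph with m ≥ 2 edges, one can sample in expected polynomial time a 2-packing 𝓡 with the following property. For every multiflow x, the maximum value of a Λ-routing of x in 𝓡 has expectation Ω(|x| / log m), where Λ = log^{O(1)} m.

The point is that 𝓡 is chosen without knowing x.

### Outline and credit

We partition the graph into cells with polylogarithmic boundary, using an edge-count potential as in [11]. In each cell we build pairwise meeting subgraphs, called hubs, that share *all* the boundary edges of the cell in a balanced way. This step builds on arguments of Reed and Wood [21] and Robertson and Seymour [22]. Its polynomial losses are harmless, because the boundary is polylogarithmic.

Next we colour the hubs at random. We show that every colour class preserves flows inside every cluster of a Räcke hierarchy [19]. This extends the edge splitting of [20] to graphs with no connectivity assumption, and it borrows the use of domination in vertex sampling from [9].

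Finally, we embed expanders at all levels of the hierarchy at once, using different colours. No hub is used twice, so congestion does not accumulate.

## 2. Consequences of Theorem 3

**Proof of Theorem 1.** Sample 𝓡. When a request arrives, use breadth-first search to look for a chain of at most Λ unused members joining its ends. If there is one, route the request in their union and mark them used. Otherwise reject it. Each edge is used at most twice.

Fix an optimal fractional solution x and any Λ-routing of it. Suppose the algorithm accepts a requests. The chains of accepted requests weigh at most a. Every chain of a rejected request contains one of the at most aΛ used members, so these chains weigh at most aΛ². Hence a is at least the value of the routing divided by 1 + Λ². Take expectations. ∎

**Proof of Theorem 2.** Scale the minimum capacity to one. By [2], there is a U = O(log n) such that ratio O(log n) is achievable whenever all bandwidths are at most 1/U times the minimum capacity. Split the requests of an optimal solution into three classes.

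1. Requests of bandwidth at most 1/U. Use [2] on such requests.
2. Requests routed only on edges of capacity at least U. Use [2] on that subnetwork.
3. The rest. Their total bandwidth is at most n²U, so they fit in the capacities c′(e) = min{c(e), n²U}.

Split the third class into bandwidth ranges (2^{−i−1}, 2^{−i}], for 1 ≤ i ≤ ⌈log₂ U⌉. For range i, replace each edge e by ⌊2^{i−1}c′(e)⌋ ≥ 1 parallel edges and apply Theorem 1. This respects the capacities. At most 2^{i+1}c′(e) optimal paths of the range use e, so giving each weight 1/8 yields a feasible fractional solution.

Run one of these O(log U) algorithms, chosen uniformly at random. ∎

Now use the model of [8]. A multiset Î predicts the input I. Let FP = Î∖I and FN = I∖Î, and let the error be η = OPT(FP ∪ FN).

**Corollary 4.** Consider unit requests on any simple network with integer capacities at least two. For every ε ∈ [0,1] there is an online algorithm with expected profit at least

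(1−ε)·max{0, OPT(I) − 2η} + ε·OPT(I)/log^{O(1)} n.

**Proof.** With probability ε use Theorem 2. Otherwise use the algorithm TRUST of [8], which computes an optimal solution for Î and follows it. Its profit is at least OPT(Î) − OPT(FP) ≥ OPT(I) − OPT(FN) − OPT(FP) ≥ OPT(I) − 2η. ∎

For ε ≥ 1/n, this trade-off between strict consistency and robustness is optimal up to the polylogarithmic factor. Take a path of k edges of capacity two, and predict two end-to-end requests. An algorithm that earns a 1−ε fraction of the optimum on correct predictions must accept at least 2(1−ε) of them in expectation. If two requests for each single edge then arrive, it earns at most 2 + 2εk, while the optimum is 2k.

The rest of the paper proves Theorem 3.

## 3. Parameters and tools

Until Section 8, G is connected, has maximum degree at most four, and has n vertices, where 2 ≤ n ≤ N. The parameter N exceeds a sufficiently large absolute constant. Put

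ℓ = ⌈log₂ N⌉, M = ℓ^{150}, α = ℓ^{−11},

f = M^{25}, Q = M^{34}, g = M^{40}, K = M^{41}, b = 4ℓg.

We write Õ(1) for ℓ^{O(1)}. "With high probability" means with probability 1 − N^{−ω(1)}.

Let e(A,B) count the edges between A and B, and let δ(A) count the edges leaving A. A graph is **φ-linked** for vertex weights w if e(A,V∖A) ≥ φ·min{w(A), w(V∖A)} for all A.

A zero-sum vector d on the vertices is **realizable** if it is the net outflow of a single-commodity flow within the capacities. Capacities are one unless stated otherwise. By max-flow min-cut, d is realizable exactly when |d(A)| is at most the capacity of the cut at A, for every A. So in a φ-linked graph, every zero-sum d with |d| ≤ φw is realizable.

We use six standard tools.

**(T1) Grouping** (cf. [10]). Suppose a connected graph has maximum degree Δ, vertex weights at most W, and total weight at least W. Then it can be partitioned into connected sets with weights in [W, (Δ+2)W]. To do so, repeatedly remove a lowest subtree of weight at least W from a rooted spanning tree, and attach the final remainder to an adjacent set.

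**(T2) Sparsest cut** [18]. A cut minimizing e(A,V∖A)/min{w(A), w(V∖A)} to within a factor O(log N) can be found in polynomial time.

**(T3) Hierarchical decomposition** [19, 7, 13]. Every connected multigraph on at most N vertices has a polynomial-time computable recursive partition into *clusters*, ending in singletons, with O(log N) levels and the following property. For a non-leaf cluster S and x ∈ S, let w_S(x) count the edges at x that leave the child of S containing x. Then the graph induced by S is Ω(1/log³ N)-linked for w_S.

We use only the weaker bounds of D = ℓ² levels and linkedness φ = ℓ^{−4}. We may assume that children are proper subsets of their parents.

**(T4) Cut-matching game** [15]. On an even number k ≤ N of vertices, a cut player repeatedly names a bisection and receives an arbitrary perfect matching across it. The cut player has a randomized polynomial-time strategy such that, after O(log² N) rounds, the union of the matchings has edge expansion at least 1/2 with constant probability. By repetition, ℓ⁴−1 rounds make the failure probability at most N^{−3}.

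**(T5) Cut counting** [14]. A weighted graph on at most N vertices with minimum cut at least λ > 0 has at most N^{2i} cuts of weight at most iλ, for each integer i ≥ 1.

**(T6) Concentration.** Consider weighted sets of size at most six, of total weight W, in which each element lies in sets of total weight at most μ. Select elements independently, each with probability at least q. Then the fully selected sets weigh at least q⁶W/2, except with probability exp(−q^{12}W/(12μ)). This is McDiarmid's inequality, since the squared bounded differences sum to at most 6Wμ.

## 4. Balanced hubs

A *clique model of order p* consists of p disjoint, connected, pairwise adjacent vertex sets. We first record two known facts about clique models, with algorithmic proofs. The first uses Mader's contraction argument.

**Lemma 5.** In a nonempty simple graph with |E| ≥ 3p²|V|, a clique model of order p can be found in polynomial time.

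**Proof.** Repeatedly delete surplus edges, delete isolated vertices, and contract edges lying in fewer than 3p² triangles, keeping the graph simple. The inequality is preserved.

At the end, the neighbourhood of a minimum-degree vertex induces a graph with at most 6p² vertices and minimum degree at least 3p². Among any three of its vertices, two have at least p² common neighbours. A triangle-free graph on more than p² vertices has an independent set of size p, found either as a neighbourhood or greedily. So there are p vertices that pairwise have at least p² common neighbours. Join them greedily by internally disjoint paths of length two. ∎

A *separation* is a pair (X,Y) with X ∪ Y = V and no edge between X∖Y and Y∖X. Its order is |X ∩ Y|. The next lemma and its proof follow Robertson and Seymour [22].

**Lemma 6.** Let Z be a set of t vertices, and let B₁,…,B_k be disjoint nonempty vertex sets, with k ≥ 2t. Assume:

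- (a) each B_i that misses Z is connected and adjacent to every other B_j;
- (b) if B_i meets Z, then each of its components meets Z;
- (c) no separation (X,Y) of order less than t has Z ⊆ X and some B_i ⊆ Y∖X.

Then one can find in polynomial time a clique model of order t with one vertex of Z in each set.

**Proof.** We use induction on |V|. Suppose first that no B_i contains an edge with an end outside Z. Then each B_i is a subset of Z or a single vertex outside Z. At least t are of the second kind, and they form a clique. By (c) and Menger's theorem, t disjoint paths join Z to this clique. These paths are the model.

Otherwise, contract an edge uv inside some B_i, with v ∉ Z. Conditions (a) and (b) persist. If (c) persists, apply induction.

If (c) fails, the original graph has a separation (X,Y) of order exactly t with Z ⊆ X, some B_h ⊆ Y∖X, and u,v ∈ Z′ := X ∩ Y. Since Z′ ≠ Z, we have Y ≠ V. By (c), there are t disjoint Z–Z′ paths inside X. It therefore suffices to apply induction to the graph on Y, with roots Z′ and sets B_j ∩ Y.

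These sets are nonempty, because B_h is adjacent to every other B_j. A component of B_j ∩ Y that misses Z′ is a component of B_j that misses Z, so it equals B_j. This gives (a) and (b). A separation (X′,Y′) violating (c) in the smaller graph would give the violating separation (X ∪ X′,Y′) in the original graph.

Condition (c) is tested by maximum flows, and each step makes one recursive call. ∎

**Lemma 7.** Let J be a connected graph of maximum degree at most four. Suppose J carries at most K terminals, at most four per vertex, and is (1/f)-linked for the terminal counts. In expected polynomial time one can find:

- a 2-packing of at most M pairwise meeting subgraphs, called *hubs*, that cover V(J);
- an assignment of each terminal to a hub containing it, with at most 7g terminals per hub.

**Proof.** If there are at most 7g terminals, take one spanning tree. Assume there are more.

Any nonempty 2-packing can be extended to cover V(J). Indeed, an edge from a covered vertex to an uncovered vertex lies in no member, so it can be added to one.

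*Step 1: many pairwise meeting subgraphs.* Put p = 2M² and s = 2p⁶, so that 36psf ≤ g. By (T1), there are disjoint connected sets U₁,…,U_p, each with at least 6sf terminals. By (T1) again, each U_i contains s disjoint connected *fine sets*, each with at least f terminals.

Fix i < j. Let each fine set of U_i supply one unit and each fine set of U_j absorb one unit, spread evenly over its terminals. This vector is realizable. By integrality of flows, there is a family 𝒫_{ij} of s edge-disjoint paths matching the fine sets of U_i to those of U_j.

We now use the dichotomy of [21].

- Suppose two distinct families have at least 6p²s pairs of paths, one from each, that share an edge. Apply Lemma 5 to this bipartite intersection graph on 2s vertices. Let B₁,…,B_p be the unions of the paths in the sets of the resulting model.
- Otherwise, choose one path uniformly from each family. Two given choices share an edge with probability less than 6p²/s = 3/p⁴. There are fewer than p⁴/8 pairs of families, so with probability more than 1/2 the chosen paths are edge-disjoint. Repeat until they are. Let B_i be a spanning tree of U_i together with the paths chosen from 𝒫_{ij} for j > i.

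In both cases B₁,…,B_p is a 2-packing of pairwise meeting subgraphs, each with an edge. Moreover, each B_i can be given a fine set that it meets, with no fine set given more than twice. Extend the B_i to cover V(J).

*Step 2: small cuts.* We claim the following.

(∗) If X is a set of fewer than M edges, then some component C_X of J−X meets every B_i and misses fewer than g terminals.

At least p−2M of the B_i avoid X. They lie in one component C_X, which therefore meets every B_i. They are given at least p/2−M fine sets. At least p/2−2M ≥ M of these contain no edge of X, and so lie in C_X. Thus C_X has at least Mf terminals. Fewer than M edges leave C_X, so by linkedness fewer than Mf ≤ g terminals lie outside it. This proves (∗).

*Step 3: balancing.* Assign each terminal provisionally to some B_i containing it. Let ℬ consist of the 2M members with the fewest terminals. Together they have at most 2MK/p = g terminals, which we set aside.

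The union of the other members is connected and contains all remaining terminals. By (T1), it contains vertex-disjoint trees T₁,…,T_t that partition these terminals, with between g and 6g in each tree. Thus t ≤ M.

Make two copies of each edge of J, and give each B_i its own copies of its edges. Let the trees use copies owned by members outside ℬ. Define an auxiliary graph whose nodes are the t trees and all copies not used by the trees. Two nodes are adjacent if they share a vertex of J.

The members of ℬ give a clique model of order 2M ≥ 2t in this graph. Since the trees form a forest, **every edge of J has a copy that is a node**.

We check Lemma 6(c) for Z = {T₁,…,T_t}. Delete fewer than t nodes, and let B ∈ ℬ be untouched. Some tree T_i is not deleted. Let X be the set of edges with a deleted copy. By (∗), both T_i and B meet C_X. Every edge of C_X has a copy that is an undeleted node, so T_i and B are still connected.

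Lemma 6 now gives a 2-packing of t pairwise meeting subgraphs, the i-th of which contains T_i. Extend them to cover V(J). Assign the terminals of T_i to the i-th subgraph, and assign each set-aside terminal to any subgraph containing it. Each receives at most 7g terminals. ∎

## 5. Cells

Call A ⊆ V(G) **balanced** if n/4 < |A| < 3n/4 and δ(A) ≤ K².

Given a partition of G into *cells*, let H be the loopless multigraph obtained by contracting them. Write vol for the sum of degrees in H. A vertex of H is **big** if its degree is at least K/2, and **small** otherwise.

**Lemma 8.** In expected polynomial time one can find either a balanced set or the following: a partition into connected cells of size at most n/4, a 2-packing of *hubs* in G, and a hierarchy of H as in (T3). They satisfy:

- **(H1)** Each hub belongs to one vertex of H. Each vertex has at most M hubs, which pairwise meet and cover its cell. Each edge of H is assigned to one hub at each end, and these two hubs meet. Each hub is assigned at most b edges.
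- **(H2)** Every degree in H is at least g/2. Two small vertices are joined by at most Q edges.
- **(H3)** For every cluster S and every A ⊆ S, e(A,S∖A) ≥ α·min{K, vol(A), vol(S∖A)}.

**Proof.** We stop whenever we encounter a balanced set. So every set we examine with δ ≤ K² has size at most n/4 or at least 3n/4. In particular, singletons have size at most n/4. So does any union we form of two sets of size at most n/4, provided its boundary is at most K².

*Admissible partitions.* Call a set *admissible* if it is connected, has size at most n/4, has δ ≤ K, and induces a graph that is (1/f)-linked for its boundary edges. Here each boundary edge counts as a terminal at its inner end. Singletons are admissible.

Any A with |A| ≤ n/4 and δ(A) ≤ K can be partitioned into admissible sets with at most Q edges between them. To see this, put ρ = M/f. Split disconnected sets into components. Split a connected set whenever (T2) finds a cut of sparsity at most ρ. When no split is possible, all sets are (1/f)-linked.

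Consider a split whose sides have k₁ and k₂ old boundary edges and that cuts e edges, where 1 ≤ e ≤ ρ·min{k₁,k₂}. Neither side has a larger boundary than the original set. The sum of the squared boundaries falls by

2k₁k₂ − 2e(k₁+k₂) − 2e² ≥ k₁k₂ ≥ e/ρ².

Splitting into components does not increase this sum. So at most ρ²K² = Q edges are cut in total.

We maintain a partition of V(G) into admissible *parts*, starting with singletons. A *witness* is a union A of parts with |A| ≤ n/4 and δ(A) ≤ K that contains more than Q edges between distinct parts. If the construction below encounters a witness, we repartition it and restart. The number of edges between parts then falls, so there are at most 2n restarts. Assume from now on that no witness is encountered.

*Forming cells.* Call a set *light* if δ < g. Starting from the parts, merge two adjacent light sets for as long as possible. Call the resulting sets that are not light *cores*. The remaining light sets are adjacent only to cores.

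A core formed by merging has δ < 2g. Give it one hub, a spanning tree, and assign all its boundary edges to that hub. Apply Lemma 7 to every other core.

Each remaining light set picks one of its boundary edges uniformly at random. It joins the hub to which that edge is assigned, bringing the edge and a spanning tree of itself. Its other boundary edges are assigned, at its end, to that hub.

The light sets joining a given hub have expected total boundary at most 7g, and each has boundary less than g. By a Chernoff bound, this total exceeds 3ℓg with probability at most N^{−3}. Resample until no hub exceeds it.

A cell is a core together with the light sets joining its hubs. As these are added one at a time, the boundary stays at most Mb ≤ K², so the size stays at most n/4. Add each edge between cells to the two hubs to which it is assigned. This proves (H1).

A cell with boundary less than g/2 would contain more than g/2 > Q boundary edges of its core, so it would be a witness. The union of two small cells joined by more than Q edges would also be a witness. This proves (H2).

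*Expansion.* Compute the hierarchy of H. Let T be a non-root cluster with δ(T) ≤ K. Either T or its complement covers at most n/4 vertices of G; call that side T°. It is not a witness, so vol(T°) ≤ δ(T) + 2Q. Since vol(T°) ≥ g/2 ≥ 4Q, we get

vol(T°) ≤ 2δ(T).  (1)

Fix A ⊆ V(H). Label each leaf by its side of the cut at A. Label each non-leaf cluster S by a side holding at least half of w_S. Let m_S be the w_S-weight on the other side, with m_S = 0 for leaves. By (T3), Σ m_S ≤ Dδ(A)/φ.

Let 𝒯 be the set of clusters labelled differently from their parents. For T ∈ 𝒯, the inner end of each boundary edge of T disagrees with the label of T or with that of its parent. It is counted in the corresponding term m. Hence

Σ_{T∈𝒯} δ(T) ≤ 2Dδ(A)/φ.

Suppose the right side is at most K. Then (1) applies to every T ∈ 𝒯. Vertices outside all the sets T° are separated by no member of 𝒯, so they all lie on the same side of the cut. The other side therefore has volume at most 4Dδ(A)/φ. Whether or not the right side is at most K, we conclude that

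δ(A) ≥ (φ/(4D))·min{K, vol(A), vol(V(H)∖A)}.  (2)

Finally, let S be a non-leaf cluster and A ⊆ S. We have δ(A) ≤ e(A,S∖A) + w_S(A), and likewise for S∖A. By (T3),

e(A,S∖A) ≥ (φ/2)·min{δ(A), δ(S∖A)}.

Combine this with (2) and φ²/(8D) ≥ α to obtain (H3). ∎

## 6. Colouring the hubs

In Sections 6 and 7, assume that Lemma 8 returns cells.

Let Γ be the graph on the hubs in which two hubs are adjacent if they belong to the same vertex of H or are assigned the same edge. Adjacent hubs meet. Both H and Γ have maximum degree Õ(1).

We use ℓ⁶ colours. Independently, make each hub **free** with probability 1/2. Otherwise give it a uniformly random colour and a uniformly random tag, *early* or *late*. Each colour–tag pair has probability q = 1/(4ℓ⁶) ≥ ℓ^{−7}.

Let Γ_j(S) be the subgraph of Γ induced by the hubs of colour j at vertices of S. Let S_x be the parent of the leaf {x}.

**Lemma 9.** With high probability one can compute, for each x ∈ V(H), a free hub σ(x), called its *station*, and for each colour j a hub a_j(x) of colour j adjacent to σ(x), such that:

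- (a) These hubs belong to vertices within distance three of x in H[S_x].
- (b) Let S be a non-leaf cluster, j a colour, and d a vector realizable in H[S]. Place each supply or demand d(x) at a_j(x). Then some flow in Γ_j(S) meets them with load at most L = Õ(1) on each hub. The load includes flow entering or leaving the network at that hub.

Moreover:

- (c) Fix any two vertices of G. With probability at least 2^{−17}, (a) and (b) hold and each of the two vertices is *connected*. This means that a path in Γ of at most eight free hubs leads from a hub of its cell containing it to the station of its cell.

**Proof.** Fix a non-leaf cluster S and a colour j. In Steps 1, 2 and 4, edges and neighbours are those of H[S], while "big", "small" and vol still refer to H. Let deg_S denote degree in H[S]. By (H2) and (H3), deg_S ≥ αg/2.

*Step 1: local density.* Call a hub *rich* if its edges lead to at least M² distinct vertices. By (H1) and (H2), a small vertex without a rich hub has at most M·M²·Q ≤ αg/4 edges to small vertices. Therefore:

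(†) Every small vertex has a rich hub or sends at least half its edges to big vertices.

*Step 2: a dominating set.* Here "early" means early and of colour j. An edge is early if both its hubs are. Let Z = Z_j(S) be the union of those components of the graph (S, early edges) that have volume at least K/2. The set Z contains all big vertices of S, and it can only grow when S grows.

By (T6), with high probability every rich hub has edges to early hubs at M or more distinct vertices. These vertices have total volume at least Mg/2 = K/2. So a vertex with an early rich hub lies in Z.

Put β = q⁶/4. We claim that, with high probability:

(‡) Every small y ∈ S has at least β·deg_S(y) edges to Z.

This is clear if half the edges of y go to big vertices. Otherwise, let each edge from y to a small vertex z distribute one unit of weight as follows.

- If z has a rich hub, put the unit on the singleton set of one such hub.
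- If not, spread the unit evenly over the hub pairs of the edges from z to big vertices. By (†), there are at least αg/4 such edges.

If one of these sets is entirely early, then z ∈ Z. The total weight is at least deg_S(y)/2 ≥ αg/4. Each z accounts for at most Q units, so the weight on any hub is at most 4bQ/(αg) = 16ℓQ/α. Now (T6) gives (‡) for y, with failure probability at most exp(−q^{12}α²M⁶/(768ℓ)).

*Step 3: stations.* Fix x and work in H[S_x]. We define an ordered list of candidate hubs that does not depend on the colouring.

Suppose some big vertex is within distance three of x. Its hubs are the candidates, and there are at least K/(2b) = M/(8ℓ) of them. With high probability they include a free hub and a hub of every colour.

Otherwise, by (†), every vertex within distance two of x has a rich hub. In particular, x has at least M² neighbours. Take one rich hub at each neighbour as a candidate. With high probability some candidate is free.

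In this second case, each candidate has edges to M² distinct vertices z. For each such z, consider the set consisting of the hub of that edge at z and a rich hub at z. These sets are disjoint. By (T6), with high probability, for every candidate and every colour j one of these sets is entirely early in colour j. Its vertex z then lies in Z_j(S_x).

In both cases let σ(x) be the first free candidate. For each j, it is adjacent to a hub a_j(x) of colour j at a vertex z_j(x) ∈ Z_j(S_x). This proves (a).

For a vertex of cell x, fix in advance a path of at most eight hubs from a hub of x containing it to the first candidate. Two such paths are entirely free with probability at least 2^{−16}, and then they end at the stations. So (c) follows once (b) is shown to hold with high probability.

*Step 4: preserving flows.* Condition on the set of early hubs of colour j, and assume (‡). Each hub still has colour j independently with probability at least q.

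Using (T1) on the larger components, partition Z into *blocks*. Each block is connected by early edges and has volume between K/2 and Õ(1).

For the analysis, define a random map π: S → Z. It fixes every vertex of Z. Independently, it moves each y ∉ Z along a uniformly random edge from y to Z. An edge yz then gives a walk π(y), y, z, π(z) with at most three edges and six hubs. Give each possible walk its probability as its weight. By (‡), the weight on any edge is at most 1 + 1/β. The weight on any hub is therefore at most 2b/β.

Let H* be the weighted graph on the blocks whose edges are these walks. For a nonempty proper union A of blocks, its cut in H* has weight

E[e(π^{−1}(A), S∖π^{−1}(A))].  (3)

By (H3), this is at least λ := αK/2.

A walk *survives* if all its hubs have colour j. Consider a cut with weight in [iλ, (i+1)λ). By (T6), it retains at least a q⁶/2 fraction of its weight, except with probability

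exp(−i·q^{12}βαM/(192ℓ)) ≤ exp(−iℓ²).

By (T5), there are at most N^{2i+2} such cuts. So with high probability every cut of H* retains this fraction.

Now let d be realizable in H[S]. Move each d(x) to z_j(x), which lies in Z because S_x ⊆ S. Call the resulting vector d′. Each move has length at most three, we have |d(x)| ≤ deg(x), and degrees are Õ(1). So d′ is realizable in H[S] with some uniform capacity κ = Õ(1).

Since d′ is supported on Z, we have d′(A) = d′(π^{−1}(A)) for every outcome of π. Hence |d′(A)| is at most κ times (3). The block totals of d′ are therefore realizable on the surviving walks, with capacities 2κq^{−6} times their weights.

Send this flow along the walks, and correct the imbalance inside each block along a spanning tree of early edges. Blocks have Õ(1) vertices. So we realize d′ with flow Õ(1) per edge, using only edges whose two hubs have colour j.

The hubs of colour j at any one vertex form a clique in Γ. The flow therefore lifts to Γ_j(S) with load Õ(1) per hub. A union bound over S and j proves (b). ∎

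## 7. Building short chains

**Lemma 10.** One can sample a 2-packing in G with the following property. Let x be any multiflow in which each path has its ends in different cells. Then x has an Õ(1)-routing of expected value at least 2^{−18}|x|.

**Proof.** Reserve ℓ⁴ colours for each of the at most ℓ² levels. Clusters at the same level are disjoint, so they can share colours. If any step below fails, output the empty family.

*Switches.* Let S be a non-leaf cluster, and let j₀ be its first colour. By (H3), H[S] is connected. By Lemma 9(b), all the hubs a_{j₀}(v) for v ∈ S therefore lie in one component of Γ_{j₀}(S).

Place weight w_S(v) on a_{j₀}(v). By Lemma 9(a), each hub gets total weight Õ(1). Choose W = Õ(1) larger than these weights and larger than L/φ.

By (T1), partition the component into connected sets with weights between W and Õ(1). If its total weight is less than W, keep it whole. If necessary, merge two adjacent sets so that their number is even or one. Call the sets *switches*, and let R_S(v) be the switch containing a_{j₀}(v). It meets σ(v).

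*Links.* If S has more than one switch, play the game (T4) on its switches, using a new colour j in each round.

Given a bisection, let each switch on one side supply one unit and each switch on the other side absorb one unit. Spread the unit of a switch R over the vertices v with R_S(v) = R, in proportion to w_S(v). The resulting vector d satisfies |d| ≤ w_S/W ≤ φw_S/L, so Ld is realizable in H[S].

By Lemma 9(b), d can be routed in Γ_j(S) with load at most one per hub. By integrality of flows with vertex capacities, there are vertex-disjoint paths in Γ_j(S) that match the two sides perfectly. Here a path from a_j(u) to a_j(v) matches R_S(u) to R_S(v). Call these paths *links*. Each matching edge is represented by the sequence

R_S(u), σ(u), link, σ(v), R_S(v),  (4)

in which consecutive members meet.

*The packing.* Let 𝓡 consist of all free hubs, all switches and all links, each viewed as the union of its hubs. These subgraphs are connected, and no hub is used in two of them. So 𝓡 is a 2-packing.

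Except with probability at most N^{−2}, every game produces an expander. Assume this, and assume Lemma 9(a,b).

*Routing inside a cluster.* If S has k > 1 switches, they form an r-regular multigraph with r < ℓ⁴ and expansion at least 1/2. By Cheeger's inequality, after τ = O(r²ℓ) steps the lazy random walk has all transition probabilities at least 1/(2k).

So each switch can spread one unit uniformly over all switches, giving each τ-step walk at most twice its probability. If every switch spreads at most B units in this way, each switch is visited with total weight at most 2B(τ+1), because the uniform distribution is stationary.

Now consider weighted pairs u,v ∈ S in which each vertex z is an end with total weight at most 2w_S(z). Each switch is then an end with total weight Õ(1). Route each pair from R_S(u) to R_S(v) through a uniformly random switch, expand each step using (4), and add σ(u) and σ(v) at the ends. If k = 1, use the single switch.

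The resulting sequences have length Õ(1), and they put load Õ(1) on each switch and link. Every occurrence of a station σ(z) is next to an occurrence of R_S(z). A given hub is the station of only Õ(1) vertices, so stations also have load Õ(1).

*Routing through the hierarchy.* Take a path P of x with ends in cells u ≠ v. Follow the hierarchy from {u} up to the lowest common ancestor and down to {v}. For each cluster T on this route other than that ancestor, pick a uniformly random boundary edge of T and record its end in T.

This gives at most 2D vertices, beginning with u and ending with v. Each consecutive pair is drawn either from a non-leaf cluster S and a child of S, or from two children of S. Join the two stations inside S, as above.

The paths that draw from T have exactly one end in T, so their total weight is at most δ(T). Each boundary edge of T is therefore picked with expected total weight at most one.

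Edges leaving S and edges leaving a child of S are all counted in w_S. So in the pairs routed inside S, each z is an end with expected weight at most 2w_S(z). Use these probabilities as weights, and sum over the levels. This joins σ(u) to σ(v) with weight x_P for every P, with length and load Õ(1).

*Reaching the stations.* Keep P if both its ends are connected in the sense of Lemma 9(c), and add the two paths of free hubs. The paths of x ending in cell u weigh at most deg(u). Each hub is within distance eight in Γ of the hubs of only Õ(1) cells. So the added load is Õ(1).

Each P is routed with probability at least 2^{−17} − N^{−2} ≥ 2^{−18}. ∎

## 8. Proof of Theorem 3

*Reducing degrees.* Treat the components separately, ignoring loops and isolated vertices. Replace each vertex of degree d by a d×d grid, and attach its edges to distinct vertices of the first row. The resulting graph G has maximum degree at most four and at most 4m² vertices. Take N to be the larger of 4m² and the constant required in Section 3.

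Every multiflow lifts to G with the same value. A path that enters a grid at column i and leaves at column k follows column i, row i and column k. Paths start and end at the attachment points of their first and last edges. Each row and each column then carries weight at most one.

Conversely, contracting the grids maps 2-packings to 2-packings and chains to chains. So it suffices to treat G.

*Recursion.* Build a recursive partition, starting from V(G). For each set C with at least two vertices, apply Lemma 8 to G[C], always with the same N.

- If it returns a balanced set A, the children of C are the components of G[A] and G[C∖A]. Put 𝓡_C = {G[C]}.
- Otherwise, the children of C are the cells. Let 𝓡_C be the random packing of Lemma 10.

Each child is connected, has at most 3|C|/4 vertices, and has at most K² edges to the rest of C. The depth is therefore O(ℓ), and every set in the recursion has O(ℓK²) boundary edges in G.

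*Sampling.* Choose a depth uniformly at random. For each set C at that depth with at least two vertices, flip a fair coin to choose between 𝓡_C and the one-member family {G[C]}. Let 𝓡 be the union of the chosen families. The sets C are disjoint, so 𝓡 is a 2-packing.

*Analysis.* Fix a multiflow x. Assign each path to the smallest set C of the recursion that contains both its ends. Call the path *exceptional* if it leaves C, or if C was split by a balanced set.

An exceptional path of C uses a boundary edge of C or an edge of the balanced cut. So these paths weigh O(ℓK²) = Õ(1) in total, and the single member G[C] routes them all.

The other paths of C form a multiflow in G[C] with ends in different cells. By Lemma 10, 𝓡_C routes a constant fraction of their weight in expectation.

For each C, each of the two options is chosen with probability Ω(1/ℓ). Summing over C gives an Õ(1)-routing of expected value Ω(|x|/ℓ). This proves Theorem 3, and with it Theorems 1 and 2 and Corollary 4. ∎
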